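# Three-variable counting logic is universal for NP: Otto's conjecture, inversion, canonization and identification

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Boolean circuit and every K, we construct a sentence of three-variable counting logic whose models correspond bijectively, up to isomorphism, to the satisfying assignments of the circuit. No two models can be distinguished with K variables, and their common invariant can be computed without knowing any model.

It follows that Otto's conjecture FPC = PTIME ∩ C^ω_{∞ω} holds if and only if every disjoint NP pair is P-separable. In particular, it is false if P ≠ UP or P ≠ NP ∩ coNP. For every fixed k ≥ 3, it also follows that inversion of C^k-invariants is NP-complete, identification by C^k is coNP-hard, and polynomial-time C^k-canonization implies NP ⊆ P/poly.

## 1. Introduction

Graphs are finite, simple and uncoloured. Let C^k be first-order logic with counting quantifiers and k variables, and let ≡_k be equivalence in C^k. A graph G is *identified* by C^k if G ≡_k H implies G ≅ H. Its *Weisfeiler–Leman (WL) dimension* is the least k ≥ 1 such that C^{k+1} identifies it.

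The relation ≡_k has a standard polynomial-time complete invariant I_k, recalled in Section 2. *Inversion* asks whether a given table is I_k(G) for some G, and if so asks for such a G. A *C^k-canonization* is a map f such that f(G) ≡_k G, and f(G) = f(H) whenever G ≡_k H.

Write P_k = PTIME ∩ C^k_{∞ω} for the polynomial-time Boolean queries closed under ≡_k, and put P_ω = ⋃_k P_k. Fixed-point logic with counting (FPC) is contained in P_ω.

### Previous results

**Two variables.** Otto [O1, O2] gave polynomial-time inversion and canonization for C². He deduced a *recursive presentation* of P_2, that is, a recursively enumerable list of polynomially clocked machines deciding exactly its queries. Kiefer, Schweitzer and Selman [KSS] improved inversion to linear time, classified the graphs identified by C² (see also [AKRV]), and asked for the structure of the graphs identified by C^k.

**Otto's conjecture.** Otto [O3] showed that polynomial-time inversion for C³ would imply the "tempting conjecture" FPC = P_ω. For k-variable logic *without* counting and k ≥ 3, Grohe proved that the invariants cannot be inverted recursively [G1], and that polynomial-time canonization implies NP ⊆ P/poly [G2]. To my knowledge, inversion and canonization with counting, and the conjecture itself, have remained open.

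**Identification.** For fixed k ≥ 3, the best lower bound was P-hardness, due to Lichter, Raßmann and Schweitzer [LRS]. They note that "there is no apparent reason why the identification problem should not be polynomial-time decidable". Extending [FKV], they give polynomial-time algorithms for colour classes of size at most 5 and for bounded abelian colour classes. When k is part of the input, identification is EXPTIME-complete [OAI]. That reduction uses growing k.

### New results

Let Sat(Γ) be the set of satisfying assignments of a Boolean circuit Γ, and let |Γ| be the length of its description.

**Theorem 1 (universality).** Fix d ≥ 2. From a circuit Γ and an integer K ≥ 3 in unary, one can compute in polynomial time a C³-sentence ψ. Given also w ∈ Sat(Γ), one can compute in polynomial time a graph G_w. They have the following properties.

- **(a)** The graphs G_w are pairwise non-isomorphic, and up to isomorphism they are exactly the models of ψ. From any graph isomorphic to G_w one can recover Γ, K and w in polynomial time.
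- **(b)** G_w ≡_K G_{w'} for all w, w' ∈ Sat(Γ).
- **(c)** For fixed K, a polynomial-time algorithm that is given only Γ outputs a table equal to I_K(G_w) for every w ∈ Sat(Γ).
- **(d)** G_w has O(|Γ|·K^{2d/(d−1)}) vertices. For d = 2, its colour-refinement classes have size at most 2^36.

A pair (A_0, A_1) of disjoint NP sets is *P-separable* if some set in P contains A_1 and is disjoint from A_0.

**Theorem 2 (Otto's conjecture).**

- **(a)** FPC = P_ω if and only if every disjoint NP pair is P-separable. If some pair is not P-separable, then already a graph query in P_3 is not FPC-definable.
- **(b)** If P ≠ UP, there is a polynomial-time decidable class of graphs, all identified by C³, on which FPC does not capture polynomial time.
- **(c)** If the graph queries in P_k have a recursive presentation for some k ≥ 3, then there is a many-one complete disjoint NP pair.

Part (b) contrasts with proper minor-closed classes [G3] and classes of bounded rank width [GN], where the WL dimension is bounded and FPC does capture polynomial time. Complete disjoint NP pairs are conjectured not to exist [Pu]. Under that conjecture, part (c) says that no logic effectively captures P_k for any k ≥ 3.

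**Theorem 3 (inversion and canonization).** Fix k ≥ 3.

- **(a)** Deciding whether a table is I_k(G) for some graph G is NP-complete. The invariant I_k can be inverted in polynomial time on its range if and only if P = NP.
- **(b)** Some C^k-canonization has polynomial-size circuits if and only if NP ⊆ P/poly.

**Theorem 4 (identification).** Fix k ≥ 3.

- **(a)** Deciding whether a graph is identified by C^k is coNP-hard and lies in coAM. It is coNP-complete on graphs whose colour-refinement classes have size at most 2^36.
- **(b)** Counting the isomorphism types in the ≡_k-class of a given graph is #P-hard.
- **(c)** For every ε > 0, it is NP-hard to distinguish N-vertex graphs of WL dimension at least N^{1/2−ε} from those of WL dimension at most 2.

So the classification in [KSS] has no polynomial-time checkable analogue for any k ≥ 3, unless P = NP. A graph is identified by C³ exactly when its coherent closure is separable [FKV, Theorem 2.5]. Hence separability of coherent configurations is coNP-hard, even with fibres of bounded size.

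### The idea

As in the construction of Cai, Fürer and Immerman [CFI], we hide a bit w_i as the sum of shares x^i_v placed on the nodes of a grid. The product w_iw_j is then the sum of the terms x^i_v x^j_u, placed on the Cartesian square of the grid. A flow on this square certifies a quadratic equation by local conditions.

The symmetries that hide the shares must also act on the flow. We achieve this with the dihedral group of order 8. A non-abelian group is to be expected here, in view of the algorithm of [LRS] for abelian colour classes.

Multiplying additive shares in this way is familiar from private circuits [ISW], and Theorem 1(c) is analogous to a zero-knowledge simulator. The pebble strategy adapts the cops-and-robber strategy for CFI graphs [CFI, DR]. Gadget-by-gadget reconstruction of equivalent graphs appears, for linear constraints, in [KSS, LRS, OAI].

## 2. Preliminaries

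Colour the k-tuples of a graph G by their atomic types. In each round, append to the colour of a tuple, for each position j, the multiset of colours obtained by replacing its j-th entry. Then renumber the colours in lexicographic order. The stable colours are the C^k-types realized in G.

The table I_k(G) consists of:

- the order of G, in unary;
- the atomic type of each stable colour;
- the numbers n_j(τ,τ') of replacements at position j that turn a given tuple of colour τ into a tuple of colour τ'.

The same definition applies to relational structures of arity at most k. It agrees with Otto's invariant up to polynomial-time translations. In particular, the action of a permutation of positions can be recovered by refining the table jointly with its permuted copy.

We use three standard facts.

**(F1)** [H] Two tuples have the same C^k-type if and only if Duplicator wins the bijective k-pebble game from them. In each round, Spoiler lifts a pair of pebbles, Duplicator chooses a bijection between the graphs, and Spoiler places the pair on a vertex and its image. Duplicator must maintain a partial isomorphism.

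**(F2)** [GO, O1] A Boolean query is FPC-definable if and only if, for some k, it can be decided in polynomial time from I_k. The same then holds for all larger k.

**(F3)** A given C^k-sentence can be evaluated on G in polynomial time from I_k(G). Indeed, one computes for each subformula the set of colours satisfying it, using the numbers n_j for the quantifiers.

## 3. The construction

All linear algebra is over F_2. We write 1_v for a unit column vector and |y| ∈ F_2 for the sum of the entries of a vector y.

### 3.1 Equations

We replace Γ by a system in variables w_1,…,w_n. Every equation g has the form

$$w_iw_j+w_l=1 \qquad (i,j,l \text{ distinct}),$$

that is, w_l = NAND(w_i,w_j). Whenever an equation g is under discussion, i, j and l denote its indices.

To obtain the system, start with the five equations

w_3 = NAND(w_1,w_2), w_4 = NAND(w_1,w_2), w_1 = NAND(w_3,w_4), w_2 = NAND(w_3,w_4), w_2 = NAND(w_1,w_3).

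They force w_1 = w_2 = 1 and w_3 = w_4 = 0. Rewrite Γ with NAND gates, using NAND(y,w_1) for ¬y, and introduce a variable for each input and each gate. Add a negation gate for every input, so that every variable occurs in an equation. Finally add w_3 = NAND(output, w_1).

The system has O(|Γ|) equations. Its solutions correspond bijectively to Sat(Γ), and we identify the two sets.

### 3.2 The grid

Let (V,E) be the grid [L]^d, where L is least with L^{d−1} ≥ 12dK. We call the elements of V *nodes*, and fix a node o. Let 𝓕 be the set of unit squares. Let ∂ be the V×E incidence matrix and D the E×𝓕 incidence matrix. The unit squares span the cycle space, so

$$\ker\partial=\operatorname{im}D,\qquad |\partial y|=0\ \text{ for all } y.$$

**Lemma 5.** If W ⊆ V has at most 4K elements, then the grid minus W has a component U(W) containing more than half of the nodes. Consequently U(W') ⊆ U(W) whenever W ⊆ W' are two such sets.

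*Proof.* Join each of the L^{2d} ordered pairs of nodes by the path that corrects the coordinates in order. A node lies on at most dL^{d+1} of these paths, so at most a third of them meet W. Thus the squares of the component sizes sum to at least (2/3)L^{2d}, and some component has at least (2/3)L^d nodes. ∎

### 3.3 Coordinates, checks and gauges

We use the following Boolean *coordinates*:

- a vector α^i ∈ F_2^E for each variable w_i;
- a matrix γ^g ∈ F_2^{E×E} and vectors η^g, ζ^g ∈ F_2^𝓕 for each equation g.

We often omit the superscript g. The *checks* are the entries of

$$
\begin{aligned}
X^i&=\partial\alpha^i &&\in \mathbb F_2^{V},\\
R^g&=\bigl(\gamma+\alpha^i(\alpha^j)^T\bigr)\partial^T+(\alpha^l+D\eta)1_o^T &&\in\mathbb F_2^{E\times V},\\
S^g&=\partial\gamma+1_o(D\zeta)^T &&\in\mathbb F_2^{V\times E}.
\end{aligned}
$$

Each check involves boundedly many coordinates. A *parameter set* θ = (x^i, r^g, s^g) prescribes an arbitrary value for every check.

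A *gauge* h is a transformation of the coordinates of the form

$$
\alpha^i\mapsto\alpha^i+a^i,\qquad
\gamma^g\mapsto\gamma^g+\alpha^i(a^j)^T+c^g,\qquad
\eta^g\mapsto\eta^g+\lambda^g,\qquad
\zeta^g\mapsto\zeta^g+\mu^g,
$$

where a^i, c^g, λ^g, μ^g are constants. Gauges are bijections and are closed under composition, so they form a group. When we specify a gauge, all unmentioned constants are zero.

Under h, the matrix γ + α^i(α^j)^T changes by c + a^i(α^j+a^j)^T. So the new values of the checks depend only on their old values. If the old values are θ, the new values are hθ = (x',r',s'), where

$$
\begin{aligned}
x'^i&=x^i+\partial a^i,\\
r'&=r+c\,\partial^T+a^i(x^j+\partial a^j)^T+(a^l+D\lambda)1_o^T,\\
s'&=s+\partial c+x^i(a^j)^T+1_o(D\mu)^T.
\end{aligned}\tag{1}
$$

We use (1) to define hθ for every parameter set θ.

For each equation g, define the V×V matrix

$$
\Omega^g(\theta)=\partial r+s\,\partial^T+x^i(x^j)^T+x^l1_o^T+1_o1_o^T. \tag{2}
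$$

By (1), both ∂r + s∂^T and x^i(x^j)^T + x^l1_o^T change under h by

$$\partial a^i(x^j+\partial a^j)^T+x^i(\partial a^j)^T+\partial a^l\,1_o^T.$$

Therefore **Ω^g(hθ) = Ω^g(θ)**.

Call θ *valid* if Ω^g(θ) = 0 for every g. For a node p, call θ *p-valid* if Ω^g(θ)_{vu} = 0 for every g and all v,u ≠ p. Both notions are gauge invariant.

Put w(θ) = (|x^1|,…,|x^n|). The entries of (2) sum to |x^i||x^j| + |x^l| + 1. Hence w(θ) ∈ Sat(Γ) whenever θ is valid. Conversely, each w ∈ Sat(Γ) gives a valid parameter set

$$\theta_w:\qquad x^i=w_i1_o,\quad r=0,\quad s=0.$$

### 3.4 The graphs

A set of coordinates is *closed* if, whenever it contains γ^g_{ef}, it contains α^i_e and α^j_f. Gauges act on the assignments to any closed set.

We now define *sites*. Each site has a closed set of coordinates, its *scope*, and a set of at most four nodes, its *support*. Some sites also have conditions that depend on θ. In the table, e,f ∈ E, u,v ∈ V and F ∈ 𝓕, and an edge is regarded as a set of two nodes.

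| Site | Support | Conditions |
|---|---|---|
| bit α^i_e | e | none |
| bit η^g_F or ζ^g_F | ∅ | none |
| Box(g,e,f) | e ∪ f | none |
| Par(i,v) | {v} | X^i_v = x^i_v |
| Row(g,e,u) | e ∪ {u} | X^j_u = x^j_u and R^g_{eu} = r^g_{eu} |
| Col(g,v,f) | {v} ∪ f | X^i_v = x^i_v and S^g_{vf} = s^g_{vf} |
| Cell(g,v,u) | {v,u} | none |

The scope of a bit is its coordinate. The scope of Box(g,e,f) is {α^i_e, α^j_f, γ^g_{ef}}. Bits and boxes are the *basic* sites.

Par, Row and Col are the *check sites*. The scope of a check site is the least closed set containing the coordinates in its conditions.

The scope of Cell(g,v,u) is the union of the scopes of

Par(i,v), Par(l,v), Par(j,u), Row(g,e,u) for e ∋ v, and Col(g,v,f) for f ∋ u.

The *patch* (g,v,u) consists of this cell, these check sites, and all basic sites whose scopes lie in the scope of the cell. Every site belongs to a patch.

The *ambient graph* has, for each site, a class of vertices consisting of all assignments to its scope. It has three kinds of edges.

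1. **Restriction edges.** An assignment at a site σ is adjacent to its restriction at every other basic site whose scope lies in that of σ.

2. **Box edges.** Within a box, (α,β,γ) is adjacent to (α,β+1,γ) and to (α+1,β,γ+β). These edges form an 8-cycle.

3. **Marker edges.** Number the sites 1,2,…, and fix a self-delimiting binary code of (Γ,K), with K in unary. Let M be the maximum of the number of sites and the length of the code, and pad the code with zeros to length M. Add a path of *markers* m_0,…,m_M. Join m_t to all vertices of site number t. Attach three leaves to m_0. For t ≥ 1, attach one or two leaves to m_t, according as the t-th bit of the code is 0 or 1.

Each marker, and the set of leaves at each marker, counts as a further class with empty support. Gauges fix these classes pointwise.

Gauges commute with restriction. On a box they act as

$$(\alpha,\beta,\gamma)\mapsto(\alpha+a,\ \beta+b,\ \gamma+\alpha b+c), \tag{3}$$

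which preserves both kinds of box edge. These eight maps form the dihedral group mentioned above. Thus gauges are automorphisms of the ambient graph.

Let **G_θ** be the induced subgraph obtained by deleting the assignments that violate the conditions of their site. Every class remains nonempty, so the vertex set of G_θ determines θ.

By (1), the change in R_{eu} under a given gauge depends only on X^j_u, and the change in S_{vf} depends only on X^i_v. The conditions at Row and Col sites fix these values. Therefore

$$h(G_\theta)=G_{h\theta}. \tag{4}$$

In particular, (1) is a group action. We define **G_w = G_{θ_w}**.

The attached leaves are the only vertices of degree one in G_θ. The markers are their neighbours, m_0 is the marker with three leaves, and m_t is the marker at distance t from m_0 in the subgraph induced on the markers. Hence every class is defined by a C²-formula of polynomial size that does not depend on θ.

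There are O(|Γ|L^{2d}) sites, with scopes of bounded size. For d = 2, a scope has at most 12 coordinates α, 16 coordinates γ, and 8 coordinates η or ζ. This proves Theorem 1(d).

## 4. Two algebraic lemmas

Two parameter sets *agree at a node v* if they have the same entries x^i_v, the same column v in every r^g, and the same row v in every s^g. Write θ ∼_p θ' if they agree at every node other than p. We use three immediate consequences of the definitions.

- If θ ∼_p θ', then hθ ∼_p hθ', by (1).
- If θ ∼_p θ', then every class whose support misses p is the same in G_θ and G_θ'.
- Let δx, δr, δs be the differences between two p-valid parameter sets. If every δx^i vanishes outside p, then (2) gives

$$
\sum_{e\ni v}\delta r_{eu}=\sum_{f\ni u}\delta s_{vf}\qquad\text{for all } v,u\ne p. \tag{5}
$$

In the next two proofs we apply successive gauges to θ, for all variables and equations simultaneously. The symbol δ always denotes the *current* difference from θ'.

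**Lemma 6.**

- **(a)** If θ and θ' are p-valid, one can find in polynomial time a gauge h with hθ ∼_p θ'.
- **(b)** If θ and θ' are valid and w(θ) = w(θ'), then hθ = θ' for some gauge h.

*Proof.* (a) Let κ be an E×V matrix whose column v is the edge set of a path from v to p, with column p equal to zero. Then ∂κy = y + |y|1_p for every y. Apply three gauges.

1. Take a^i = κ δx^i. Afterwards δx^i vanishes outside p, so (5) holds from now on.

2. Take c = δr κ^T. This adds δr(∂κ)^T to δr, so δr now vanishes outside column p. By (5), (δs ∂^T)_{vu} = 0 for v,u ≠ p.

3. Take c = κ δs. This makes δs vanish outside row p. It adds κ(δs ∂^T) to δr, with δs as after step 2. For u ≠ p, column u of δs ∂^T is supported on p, so κ annihilates it. Hence δr still vanishes outside column p.

(b) Apply (a) with p = o. Gauges preserve w(θ), so |δx^i| = 0 and therefore δx^i = 0. Write δr = ρ1_o^T and δs = 1_oσ^T. Validity gives

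$$(\partial\rho)1_o^T=1_o(\partial\sigma)^T.$$

Thus ∂ρ and ∂σ vanish outside o. Their entries sum to zero, so they vanish everywhere. Hence ρ = Dλ and σ = Dμ for some λ and μ. The gauge with these constants removes the remaining difference. ∎

The second lemma moves the discrepancy between two valid parameter sets along one edge, without disturbing the rest of the graph.

**Lemma 7.** Let e_0 = {p,q} be an edge. Let θ and θ' be valid, and suppose that they agree at all nodes outside e_0. Then there is a gauge h with hθ ∼_q θ' that fixes every vertex whose class has support disjoint from e_0.

*Proof.* Apply three gauges.

1. Take a^i_{e_0} = δx^i_p. Afterwards δx^i vanishes outside q. By (1), r changes only in row e_0, and s changes only in column e_0.

2. Take c_{e,e_0} = δr_{ep} for all e ≠ e_0. This changes r only in columns p and q, and s only in column e_0. Afterwards δr_{eu} = 0 whenever e ≠ e_0 and u ≠ q.

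3. Take c_{e_0,f} = δs_{pf} for all f. This changes r only in row e_0, and s only in rows p and q. Afterwards row p of δs is zero, and δs_{vf} = 0 whenever v ≠ q and f ≠ e_0.

Now use (5) with q as the excluded node. At (p,u) with u ≠ q, it reads δr_{e_0,u} = 0. So δr vanishes outside column q. At (v,p) with v ≠ q, it then reads δs_{v,e_0} = 0. So δs vanishes outside row q.

The three gauges alter only coordinates that have e_0 as an index. If the support of a site is disjoint from e_0, its scope contains no such coordinate. ∎

## 5. Definability: proof of Theorem 1(a)

We also use the word *patch* for the subgraph induced on the classes of a patch. Isomorphisms of patches must preserve each class. The patch (g,v,u) of G_θ and the entry Ω^g(θ)_{vu} depend only on the boundedly many parameters at its check sites.

The two box-neighbours of a box vertex have different values of (α,β), and the box is connected. This gives the following rigidity property.

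**(R)** Once the vertices of its two bit classes and one vertex of a box are named, all vertices of the box are determined by adjacency. In particular, every class-preserving automorphism of a box together with its two bit classes has the form (3).

For the second assertion, compose the automorphism with a map (3) so that it fixes both bit classes and the vertex (0,0,0).

**Lemma 8.** For each patch P of each G_θ, there is a C³-sentence of polynomial size saying that the subgraph induced on the corresponding classes is isomorphic to P.

*Proof.* Choose a vertex z in the cell class of P and reserve one variable for it. We define each vertex of P from z, reusing the other two variables.

Each basic class contains exactly one neighbour of z. This defines both vertices of each bit class and one vertex of each box. By (R), the remaining box vertices are defined successively by adjacency to vertices already defined. Every other vertex is determined by its class and its basic neighbours, because its scope is a union of basic scopes.

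The sentence says that, for some z, these formulas define distinct single vertices, these vertices exhaust the classes of the patch, and their adjacencies are as in P. It has bounded size apart from the formulas defining the classes. ∎

Let **ψ** be the conjunction of the following statements.

1. The markers and leaves are as prescribed. Every other vertex is adjacent to exactly one marker, and that marker is m_t for a site number t.
2. The ends of every edge not incident with a marker lie in classes of a common patch.
3. Each patch (g,v,u) is isomorphic to the corresponding patch of G_θ for some θ with Ω^g(θ)_{vu} = 0.

For each patch, statement 3 is a bounded disjunction of sentences from Lemma 8. So ψ is a C³-sentence computable in polynomial time from Γ and K. It holds in G_θ for every valid θ.

**Lemma 9.** Every model H of ψ is isomorphic to G_θ for a valid θ.

*Proof.* Label each bit class of H arbitrarily by 0 and 1. Each box, together with its two bit classes, is isomorphic to the standard one. After composing with a map (3), we may assume that this isomorphism respects the bit labels. Use it to label the box.

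Consider a patch (g,v,u). There is an isomorphism φ onto it from the patch of some G_{θ_0} with Ω^g(θ_0)_{vu} = 0. In terms of our labels, φ acts on each bit class by a translation. By (R), it acts on each box by a map (3), whose constants a and b are the translations of its two bits. Thus φ agrees on all basic classes of the patch with a single gauge h.

By (4), φh^{-1} is an isomorphism from the patch of G_{hθ_0} to the patch of H, and it preserves all basic labels. In particular, the basic neighbours of each non-basic vertex are the restrictions of a unique assignment to its scope. Label the vertex by that assignment. This label does not depend on the patch, because every patch containing a site contains all basic sites within its scope.

Each labelled patch of H now equals the corresponding patch of its own graph G_{hθ_0}. Define θ by reading x, r and s from the labelled Par, Row and Col classes of H. On the check sites of each patch, θ agrees with the corresponding hθ_0. Hence

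$$\Omega^g(\theta)_{vu}=\Omega^g(h\theta_0)_{vu}=0,$$

so θ is valid, and H and G_θ have the same labelled patches. Statements 1 and 2 account for all remaining vertices and edges. ∎

By Lemmas 9 and 6(b), every model of ψ is isomorphic to G_w for some w ∈ Sat(Γ).

Given such a graph, read (Γ,K) from the leaves. Label the bit classes arbitrarily and read each x^i from the Par classes. Changing the labels adds a vector ∂a^i to x^i, which leaves |x^i| unchanged. So this procedure returns w_i = |x^i| for every labelling. It recovers w in polynomial time, and shows that distinct assignments give non-isomorphic graphs. This proves Theorem 1(a).

## 6. Indistinguishability: proof of Theorem 1(b)

From now on, a *tuple* assigns vertices to some of the K variables. For a tuple ȳ, write U(ȳ) = U(W), where W is the union of the supports of the classes of its entries. Gauges preserve classes, so U(hȳ) = U(ȳ).

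**Lemma 10.** Let θ and θ' be valid, let ȳ be a tuple in G_θ, and let p ∈ U(ȳ). If hθ ∼_p θ', then ȳ in G_θ and hȳ in G_θ' have the same C^K-type.

*Proof.* Call a position (ȳ,z̄) *good at p* if p ∈ U(ȳ) and some gauge h satisfies hθ ∼_p θ' and hȳ = z̄. A good position is a partial isomorphism, because h is an automorphism of the ambient graph and both graphs are induced subgraphs of it.

Suppose that the position is good at p, and let q ∈ U(ȳ) be adjacent to p. Lemma 7, applied to hθ and θ', gives a gauge h' that fixes z̄ and satisfies h'hθ ∼_q θ'. So the position is good at q. As U(ȳ) is connected, the position is good at every node of U(ȳ).

Duplicator maintains a good position. Lifting a pebble preserves goodness, by Lemma 5. Suppose now that at most K−1 pebble pairs remain, on (ȳ,z̄).

For each class Y, choose a node p_Y ∈ U(ȳy), where y is any vertex of Y. Then p_Y ∈ U(ȳ). Let h_Y witness goodness at p_Y. The support of Y misses p_Y, so h_Y maps the class Y of G_θ bijectively onto the class Y of G_θ'.

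Duplicator plays the union of these bijections. If Spoiler chooses y ∈ Y, then h_Y witnesses that the new position is good at p_Y. The lemma follows from (F1). ∎

Lemma 6(a) and Lemma 10, applied to the empty tuple, give G_θ ≡_K G_θ' for all valid θ and θ'. This proves Theorem 1(b).

## 7. Computing the invariant: proof of Theorem 1(c)

Finding a valid parameter set requires a satisfying assignment. However, parameter sets with a single defect per equation are easy to write down.

For each node p, fix a path t_p ∈ F_2^E from o to p. For nodes p and q, define θ_{pq} by

$$x^i=0,\qquad r^g=t_p1_o^T,\qquad s^g=1_p\,t_q^T.$$

Then

$$\Omega^g(\theta_{pq})=(1_o+1_p)1_o^T+1_p(1_o+1_q)^T+1_o1_o^T=1_p1_q^T.$$

So θ_{pq} is both p-valid and q-valid.

A *view* is a triple (θ,p,ȳ) in which θ is p-valid, ȳ is a tuple in G_θ, and p ∈ U(ȳ). It is *standard* if θ = θ_{pp}. For fixed K there are polynomially many standard views.

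The algorithm below runs in polynomial time on every circuit. For its analysis, assume that Γ is satisfiable and fix w ∈ Sat(Γ).

**The type of a view.** Let (θ,p,ȳ) be a view. Lemma 6(a), applied to θ_w and θ, gives a valid θ* with θ* ∼_p θ. The tuple ȳ also lies in G_{θ*}. Define the *type* of the view to be the C^K-type of ȳ in G_{θ*}. By Lemma 10, it does not depend on the choice of θ*. It is realized in G_w, since θ* can be chosen as a gauge image of θ_w.

Two operations preserve the type.

**(V1)** If hθ ∼_p θ', replace (θ,p,ȳ) by (θ',p,hȳ).

Indeed, hθ* is valid, hθ* ∼_p θ', and h is an isomorphism from G_{θ*} to G_{hθ*}.

**(V2)** If q ∈ U(ȳ) is adjacent to p and θ is also q-valid, replace (θ,p,ȳ) by (θ,q,ȳ).

To see this, choose valid θ_1 ∼_p θ and θ_2 ∼_q θ. They agree outside {p,q}. Lemma 7 gives a gauge h that fixes ȳ and satisfies hθ_1 ∼_q θ_2. Now apply Lemma 10.

**Transport.** Let (θ_{pp},p,ȳ) be a standard view, and let q ∈ U(ȳ) be adjacent to p. Using Lemma 6(a), compute gauges h and h' with hθ_{pp} ∼_p θ_{pq} and h'θ_{pq} ∼_q θ_{qq}. Operations (V1), (V2) and (V1) give

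$$
(\theta_{pp},p,\bar y)\to(\theta_{pq},p,h\bar y)\to(\theta_{pq},q,h\bar y)\to(\theta_{qq},q,h'h\bar y).
$$

By repeating this along a path in U(ȳ), we can compute a standard view of the same type at any node of U(ȳ). The computation does not use w.

**Replacement lists.** Let ν be a standard view with a full K-tuple, and let j be a position. We compute a list Λ_j(ν) of standard views.

Delete the j-th entry, leaving a tuple ȳ. For each class Y, do the following.

1. Choose q ∈ U(ȳy), where y is any vertex of Y.
2. Transport the shortened view to a standard view (θ_{qq},q,z̄).
3. For each vertex z in the class Y of G_{θ_{qq}}, list the view obtained by inserting z at position j.

The class Y of G_{θ_{qq}} equals the class Y of G_{θ*} for every valid θ* ∼_q θ_{qq}. So the listed views have, with multiplicity, the types of all extensions of z̄ by a vertex of Y in G_{θ*}.

The class Y is defined by the same formula in all our graphs, and the logic can count. Hence this multiset of types is determined by the type of z̄, which transport has preserved. Taking all classes together, we obtain:

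> If a tuple of G_w has the type of ν, then the types of the views in Λ_j(ν) are, with multiplicity, the types obtained by replacing the j-th entry of that tuple by each vertex of G_w.

**Refinement.** Run the refinement of Section 2 on the standard views with full K-tuples. Start from their atomic types, and use the lists Λ_j in place of replacements. By induction, each view receives in each round the colour that tuples of its type receive in G_w.

The types of these views form a nonempty set of types of G_w that is closed under replacing an entry. So every type of a K-tuple of G_w occurs. The two refinements therefore have the same colours in each round, in the same order, and they stabilize together.

The atomic types and the numbers n_j can now be read off. The order of G_w is the length of any list. The resulting table is I_K(G_w). This completes the proof of Theorem 1. ∎

## 8. Consequences

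We take d = 2 unless stated otherwise. Write T_K(Γ) for the table computed in Theorem 1(c).

### Proof of Theorem 2

**(a)** Suppose that every disjoint NP pair is P-separable. Let Q ∈ P_k be a query over any finite relational vocabulary. We may assume that k is at least the arity. The sets

$$\{I_k(A):A\notin Q\}\quad\text{and}\quad\{I_k(A):A\in Q\}$$

are disjoint. They are in NP, because the table contains the size of A in unary. A polynomial-time separator decides Q from I_k, so Q is FPC-definable by (F2).

Conversely, let (A_0,A_1) be a disjoint NP pair. For a string z, construct a circuit Γ_z that accepts (b,y) exactly when y witnesses z ∈ A_b. Use dummy gates to record z in its description. Call b the *tag* of the assignment.

Let Q be the class of graphs isomorphic to some G_w built from a pair (Γ_z,K), where z and K ≥ 3 are arbitrary and w has tag 1.

The class Q is decidable in polynomial time. Read the code (Γ,K), check that Γ = Γ_z for the recorded z, evaluate ψ, and recover w.

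The class Q is also closed under ≡_3. If G_w ∈ Q, then z ∈ A_1. By disjointness, all satisfying assignments of Γ_z have tag 1, so all models of ψ lie in Q. Hence Q ∈ P_3.

Suppose that Q is FPC-definable. By (F2), a polynomially clocked algorithm decides it from I_k for some k ≥ 3. Run this algorithm on T_k(Γ_z). If z ∈ A_b, that table is the invariant of a graph G_w with tag b, so the output is b. Thus (A_0,A_1) is P-separable.

**(b)** Take a language in UP \ P. It gives polynomial-time constructible circuits Γ_z, each with at most one satisfying assignment, whose satisfiability cannot be decided in polynomial time from z. Let Γ_{z,t} be a copy of Γ_z whose description records z and an input position t.

Let 𝒞 consist of all models of the sentences ψ built from pairs (Γ_{z,t},K). This class is decidable in polynomial time, as in (a). By Theorem 1(a), each member is identified by C³, and the query "the t-th bit of w is 1" is decidable in polynomial time on 𝒞.

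Suppose that an FPC-sentence defines this query on 𝒞. By (F2), for a suitable fixed k we can evaluate it on the tables T_k(Γ_{z,t}) for all t. If Γ_z is satisfiable, this yields its satisfying assignment. Testing the resulting string decides the language in polynomial time, a contradiction.

**(c)** Let M_1,M_2,… be a recursive presentation of the graph queries in P_k. For b ∈ {0,1}, let B_b be the set of triples (m,Γ,1^t) such that:

- M_m is enumerated within t steps; and
- for some w ∈ Sat(Γ), M_m outputs b within t steps on the graph G_w built from (Γ,k).

Both sets are in NP. They are disjoint by Theorem 1(b).

Given a disjoint NP pair (A_0,A_1), the query Q from part (a) lies in P_3 ⊆ P_k, so some M_m decides it. For a sufficiently large polynomial π, the map z ↦ (m,Γ_z,1^{π(|z|)}) sends A_0 into B_0 and A_1 into B_1. Thus (B_0,B_1) is many-one complete. ∎

### Proof of Theorem 3

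**(a)** Membership in NP follows by guessing the graph.

Given Γ, take K = k and compute ψ and T = T_k(Γ). Evaluate ψ on T by the procedure in (F3). Output T if the result is true, and otherwise output a fixed table that is not an invariant.

If Γ is satisfiable, the output is I_k(G_w). Conversely, if the output is I_k(H), then H satisfies ψ, so Γ is satisfiable. This proves NP-hardness.

Suppose that some polynomial-time algorithm inverts I_k on its range. Run it with a clock on T and test whether its output satisfies ψ. This decides satisfiability, so P = NP. Conversely, if P = NP, prefix search on adjacency matrices gives an inversion.

**(b)** If NP ⊆ P/poly, prefix search gives polynomial-size circuits for the lexicographically least graph that is ≡_k-equivalent to the input.

Conversely, let f be a C^k-canonization with polynomial-size circuits. Given Γ and w ∈ Sat(Γ), build G_w with K = k, apply f, and decode the result. By Theorem 1(a,b), this gives a satisfying assignment can(Γ) that does not depend on w.

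We finish with the tournament argument used for p-selective sets [Ko]; compare the result of [G2]. For distinct circuits Γ and Γ' of description length n, let J{Γ,Γ'} be a circuit that depends only on the unordered pair. Its satisfying assignments consist of a choice of one of the two circuits and a satisfying assignment for that circuit. If both are satisfiable, say that Γ *beats* Γ' when can(J{Γ,Γ'}) chooses Γ.

This defines a tournament on the at most 2^n satisfiable circuits of length n. Every nonempty tournament has a vertex beaten by at least half of the other vertices. Repeatedly select such a vertex, and delete it together with all vertices that beat it. We obtain a set Δ of at most n+1 circuits such that every satisfiable circuit of length n lies in Δ or beats a member of Δ.

Take as advice the set Δ, a satisfying assignment for each of its members, and the circuits for f of the required sizes. On input Γ, accept if Γ ∈ Δ. Otherwise, for each Γ' ∈ Δ, use its assignment to compute can(J{Γ,Γ'}). Accept if one of the results supplies a satisfying assignment of Γ. This decides satisfiability, so NP ⊆ P/poly. ∎

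### Proof of Theorem 4

Given Γ, let Γ⁺ accept (b,y) if either b = 0 and y = 0, or b = 1 and y ∈ Sat(Γ). The all-zero assignment satisfies Γ⁺, so for any K ≥ k we can construct the graph G_0 for (Γ⁺,K). By Theorem 1(a,b), its ≡_k-class contains exactly

$$1+\#\mathrm{Sat}(\Gamma)$$

isomorphism types. This proves (b) and the coNP-hardness in (a). The bound on the colour classes is Theorem 1(d).

For the upper bounds, G is not identified exactly when some graph H of the same order satisfies H ≡_k G and H ≇ G. Graph non-isomorphism is in AM [GMW, GS], and AM is closed under polynomially bounded existential quantification [BM]. So identification is in coAM. If the colour-refinement classes have bounded size, isomorphism is decidable in polynomial time [FHL], and identification is in coNP.

For (c), take K = |Γ⁺|^t for a constant t. The order of G_0 is

$$N=O\bigl(K^{2d/(d-1)+1/t}\bigr).$$

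For sufficiently large constants d and t, and after padding Γ to a sufficiently large size, we have K ≥ N^{1/2−ε}. If Γ is unsatisfiable, C³ identifies G_0, so its WL dimension is at most 2. If Γ is satisfiable, C^K does not identify G_0, so its WL dimension is at least K. ∎
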